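\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\title[Robustly universal dynamics and robust tangency]{Robustly universal dynamics
 and robust homoclinic tangency of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C29, Secondary: 37C20, 37D30}

\def\RR{\mathbb{R}}
\def\cU{\mathcal{U}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\bz{\bar z}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{qtn}[thm]{Question}

\begin{document}

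\begin{abstract}
On any closed manifold of dimension $d\geq 4$, we construct a non-empty open set
of $C^\infty$ diffeomorphisms in which \emph{every} diffeomorphism
\begin{enumerate}
\item is universal in dimension $d-2$: its renormalized iterations approximate
all orientation preserving embeddings of the $(d-2)$-dimensional ball, and
\item has, for each $n$ and each $c\leq d/2-1$, a basic set with a robust
homoclinic tangency of order $n$ and codimension $c$.
\end{enumerate}
Universality was known as a Baire generic property, and tangency of high order
as a dense one. The second result answers a question of Mints and Turaev.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Blenders and degenerate phenomena}
A blender, introduced by Bonatti and D\'iaz \cite{BD96}, is a hyperbolic set whose
stable set meets every disk of an open family, although these disks are too small
in dimension to be transverse to a stable manifold. It turns a phenomenon of positive
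codimension into a robust one. Blenders acting on derivatives have made more
degenerate phenomena robust. Berger \cite{Be16} used them on jets with respect to a
parameter (see also \cite{BCP17}). Barrientos and Raibekas \cite{BR17} used them on
tangent planes to obtain homoclinic tangency of large codimension, and Asaoka
\cite{As22} reached the largest codimension by intersecting two of them.

In each of these constructions, the number of conditions to be met is fixed before the
open set is chosen. The aim of this paper is to remove this restriction. We give a
single open set, defined by conditions on four derivatives, in which every
diffeomorphism meets arbitrarily many conditions on derivatives of arbitrarily high order.
We state the two results in the next two subsections, and outline the proofs in the last one.

Throughout, $M$ is a closed manifold of dimension $d$, and $B^k(r)=[-r,r]^k$.

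\subsection{Universal dynamics}
Let $f\in\Diff^\infty(M)$. Suppose that a $C^r$ embedding $\iota:\RR^p\to M$ and an
integer $n\geq1$ satisfy $f^n(\iota(B^p(1)))\subset\iota(\RR^p)$. Then the map
$\iota^{-1}\circ f^n\circ\iota:B^p(1)\to\RR^p$ is called a \emph{renormalized iteration}
of $f$ of class $C^r$. We say that $f$ is \emph{$p$-universal} if, for every finite
$r$, every orientation preserving $C^\infty$ embedding $B^p(1)\to\RR^p$ is a
$C^r$-limit of such maps. A $p$-universal diffeomorphism contains a copy of every robust
phenomenon of dynamics in the $p$-dimensional ball.

Bonatti and D\'iaz \cite{BD03} found open sets of three-dimensional diffeomorphisms
in which universality is $C^1$-generic. For surfaces and higher regularity, generic
universality was proved by Gonchenko, Turaev, and Shilnikov \cite{GTS07} and by Turaev
\cite{Tu15}. Asaoka, Shinohara, and Turaev \cite{AST17,AST21} proved it for the
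one-dimensional center dynamics near certain heterodimensional cycles. Recently, Mints and
Turaev \cite{MT26} proved generic universality in dimension one, and in dimension two
near a bi-focus, in Newhouse domains of any dimension.
All these results use Baire's theorem: each map to be approximated is created by
a new perturbation. They leave open the possibility that universality is exceptional
from every other point of view. Our first result shows that it can hold with no exception.

\begin{thmA}
If $d\geq4$, then there exists a non-empty $C^4$-open subset $\cU$ of
$\Diff^\infty(M)$ such that every $f\in\cU$ is $p$-universal for all $2\leq p\leq d-2$.
\end{thmA}

In particular, the conclusion holds for every analytic map in $\cU$, and at every
parameter of every family in $\cU$. The definition in \cite{MT26} also asks for
approximation of the maps $(Y,W)\mapsto(\Psi(Y),0)$ with $\Psi$ a non-invertible map in
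dimension $p$. For $2p\leq d-2$ this follows from Theorem A. Indeed, such a map is a limit of the
embeddings $(Y,W)\mapsto(\Psi(Y)+\delta SW,\delta Y)$, where $W\in\RR^p$ and
the isometry $S$ is chosen to make them orientation preserving.

The disks that we find are of saddle type in the normal direction, so Theorem A says
nothing about attractors of $f$. Our method does not treat $p\geq d-1$.

\subsection{Robust homoclinic tangency of high order}
By a \emph{basic set} we mean a locally maximal and topologically transitive
hyperbolic set. Suppose that an unstable manifold $W^u$ and a stable manifold $W^s$ of a basic
set are tangent at a point. The dimension $c$ of the intersection of their tangent spaces is
the \emph{codimension}, or corank, of the tangency. Restrict local defining functions of $W^s$
to $W^u$, and eliminate the regular equations by the implicit function theorem. What
remains is a germ
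\[
\Delta:(\RR^c,0)\to(\RR^c,0),\qquad D\Delta(0)=0,
\]
which we call a \emph{contact map}. It is unique up to contact equivalence. The tangency
has \emph{order} $n$ if the first non-zero Taylor term of $\Delta$ has degree $n+1$.
A basic set exhibits a tangency of a given type \emph{$C^r$-robustly} if its continuation
exhibits one for every $C^r$-close diffeomorphism.

Newhouse \cite{Ne79} showed that robust tangency of order one appears near every homoclinic
tangency on a surface. In the resulting open sets, maps with tangencies of all orders are
dense. This is proved in \cite{GTS07} for surfaces and in \cite{MT26} in general. These
tangencies belong to periodic orbits, so a small perturbation destroys them.
The robust tangencies of \cite{BR17,As22} have large codimension, but nothing is
asserted about their higher jets. Mints and Turaev posed the following question.

\begin{qtn}[{\cite[Question 2]{MT26}}]
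Can a basic set exhibit homoclinic tangency of high order robustly?
\end{qtn}

The second result answers it. All orders, and all finite jets of contact maps,
occur at once for every diffeomorphism in one open set.

\begin{thmB}
The set $\cU$ in Theorem A can be chosen with the following property. Let $f\in\cU$,
$1\leq c\leq d/2-1$, and $n\geq1$. Let $R:\RR^c\to\RR^c$ be a polynomial map with $R(0)=0$
and $DR(0)=0$. Then $f$ has a basic set which exhibits $C^{n+1}$-robustly a homoclinic
tangency of codimension $c$ with a contact map
\[
\Delta(u)=R(u)+O(\|u\|^{n+1}).
\]
\end{thmB}

Taking $n+1$ in place of $n$, and $R$ non-zero and homogeneous of degree $n+1$, we obtain a
$C^{n+2}$-robust tangency of order exactly $n$. The basic set depends on $c$, $n$, and $R$.
Theorem B does not cover the largest codimension $c=\lfloor d/2\rfloor$ treated in \cite{As22}.

\begin{qtn}
Is $d\geq 2c+2$ necessary for robust tangency of codimension $c$ and arbitrarily high order?
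\end{qtn}

\subsection{Outlines of proofs}
The maps in $\cU$ are close to a skew product over a horseshoe with $p$-dimensional
fibers. The $2$-jets of the fiber maps deviate from a homothety with all possible signs.
By choosing the symbols one at a time, we can therefore steer the position, the derivative, and the
second derivative of a composition. We first contract the fiber to a very small scale
$\rho$. We then use about $1/\rho$ neutral symbols, whose composition follows
a prescribed quadratic vector field at that scale. Finally we expand back. Quadratic vector
fields generate all higher order terms, so the middle part approximates any prescribed diffeomorphism
$\Phi$ as well as we like. The two ends do not fit exactly, and the result is
$E\circ\Phi$ with an error $E$. This error depends on $\Phi$ and does not tend to the identity. However, it stays
in a fixed compact set of maps close to the identity. This is Theorem \ref{thm:key},
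proved in Section \ref{sec:key}, on which both results rest.

To prove Theorem A we must remove the error without knowing it. In Section
\ref{sec:universal} we choose $\Phi$ so that, for \emph{every} small $E$, a renormalization of
$E\circ\Phi$ has half the error. The constant term of the error cancels along a cycle of
rotated disks. Its linear term is compensated in one of finitely many prepared copies of
the cycle. Its higher terms decrease under rescaling.
In Section \ref{sec:tangency} we prove Theorem B. There, compactness of the set of errors
lets us build a blender in the space of $n$-jets of submanifolds.

Several ideas come from earlier work. Lifting a blender to a bundle of jets follows
\cite{Be16,BR17,As22}. Sign conditions on nonlinear terms appear in \cite{AST17}.
Keeping compositions quasi-conformal by a covering property on derivatives is due to Fakhari,
Nassiri, and Rajabzadeh \cite{FNR}. Approximation by Lie brackets is standard in
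control theory (see \cite{AC09}), and approximation by compositions of simple
polynomial maps is the basis of \cite{Tu03,Tu15}. The cancellation in Section
\ref{sec:universal} is modeled on dynamical decoupling \cite{VKL99} and its use in \cite{BG21}.
Its repetition at successive scales recalls the error correction in \cite{Ga01}.

\section{Realization of diffeomorphisms up to small errors}
\label{sec:key}

\subsection{Cross maps and the open set}
We use the box norm, and $e_1,e_2,\dots$ is the standard basis. The constants in $O(\cdot)$
depend only on $d$ unless stated otherwise. A set of smooth maps on a cube is \emph{bounded}
if it is bounded in every $C^r$-norm. We use two consequences of interpolation. A bounded sequence
which converges uniformly converges in $C^\infty$. Also,
$\|u\|_{C^2}=O(\|u\|_{C^0}^{1/3}\|u\|_{C^3}^{2/3})$.
The next lemma is a form of the disk theorem \cite[Chapter 8]{Hi}.

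\begin{lemma}
\label{lemma:paste}
Let $\Omega\subset\RR^k$ be open and connected, with $k\geq2$. Suppose that finitely many
disjoint embedded cubes in $\Omega$ are mapped to disjoint subsets of $\Omega$
by orientation preserving embeddings. Then these embeddings extend to a diffeomorphism
which is isotopic to the identity by an isotopy with compact support in $\Omega$.
\end{lemma}

Fix $2\leq p\leq d-2$ and put $l=d-p-1$. In coordinates
$(x,y,z)\in\RR^l\times\RR^p\times\RR$, a map $G=(F,H)$ defined on a product of cubes is a
\emph{cross map} of a diffeomorphism $g$ if
\[
g(x,y,H(x,y,\bz))=(F(x,y,\bz),\bz).
\]
We call the set of points $(x,y,H(x,y,\bz))$ its \emph{source}. For a map $\Psi$ on a subset of
$\RR^p$, put $[\Psi](x,y,\bz)=(0,\Psi(y),0)$.

Let $\cD$ be the set of diffeomorphisms of $\RR^p$ which are isotopic to the identity by an
isotopy with compact support in $\Int B^p(3)$. An \emph{$\eps$-error} is a smooth map
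$E:B^p(3)\to\RR^p$ with $\|E-\id\|_{C^2}\leq\eps$.

\begin{thm}
\label{thm:key}
Let $\eps_0>0$ be small. There exists a diffeomorphism $f_0$ supported in a given ball of $M$
such that the following holds for every $f\in\Diff^\infty(M)$ which is sufficiently $C^4$-close to
$f_0$ on that ball. There exist a chart $(X,Y,Z)$ and a $C^\infty$-compact set $\cE$ of
$\eps_0$-errors with this property. For any $\Phi_1,\dots,\Phi_N\in\cD$, there exist
$E_1,\dots,E_N\in\cE$, positive integers $n_\nu$, and cross maps $G_{i,\nu}$ of $f^{n_\nu}$ in
this chart such that
\[
G_{i,\nu}\to[E_i\circ\Phi_i]\quad\text{in $C^\infty$ on }
B^l(1/4)\times B^p(3)\times B^1(1/4)\qquad(\nu\to\infty).
\]
For each $\nu$, any two of the $G_{i,\nu}$ coincide or have disjoint sources.
\end{thm}

We now define $f_0$. We take $\tau>0$ small depending on $\eps_0$, and then
$0<\eps\leq\tau^4$ small. A \emph{symbol} is a pair $i=(\lambda,\sigma)$, where
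$\lambda\in\{2/3,1,3/2\}$ and $\sigma:\RR^p\to\RR^p$ is a polynomial map of degree two all of whose
coefficients are $\pm1$. We write $\sigma=\sigma_0+\sigma_1+\sigma_2$ for its homogeneous parts. Let
$\chi$ be a bump function supported in $B^p(100)$ and equal to $1$ on $B^p(50)$, and put
\[
g_i(y)=\lambda\bigl(y+\tau\chi(y)\sigma(y)\bigr).
\]
Choose distinct numbers $c_i\in(-1/2,1/2)$. For small $\kappa>0$, the maps
\[
(x,y,z)\mapsto\bigl(\kappa x+c_ie_1,\;g_i(y),\;\kappa^{-1}(z-c_i)\bigr)
\]
send the disjoint boxes $\Pi_i=B^l(2)\times B^p(101)\times[c_i-2\kappa,c_i+2\kappa]$ to
disjoint sets. By Lemma \ref{lemma:paste} they extend to a compactly supported diffeomorphism
$f_0$ of $\RR^d$. We place it in the given ball.

If $\kappa$ is small and $f$ is $C^4$-close to $f_0$, then $f$ has a cross map on
$B^l(1)\times B^p(100)\times B^1(1)$ with source in $\Pi_i$. It is $C^4$-close to
$G_i^0=(c_ie_1,g_i(y),c_i)$. Multiplying the difference by $\chi(y)$, we obtain maps
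$G_i=(F_i,H_i)$ on $B^l(1)\times\RR^p\times B^1(1)$ such that
\begin{equation}
\label{eqn:close}
\|G_i-G_i^0\|_{C^4}\leq\eps .
\end{equation}
Each derivative of $G_i$ of positive order is bounded, and $G_i$ is a cross map of $f$ where
$\|y\|\leq50$. We fix $f$ for the rest of this section.

A sequence $P_j=(x_j,y_j,z_j)$, $0\leq j\leq n$, \emph{follows} a word $w=i_0\cdots i_{n-1}$ if
\begin{equation}
\label{eqn:orbit}
(x_{j+1},y_{j+1},z_j)=G_{i_j}(x_j,y_j,z_{j+1})\qquad(0\leq j<n).
\end{equation}
If $\|y_j\|\leq50$ for all $j$, it is an orbit of $f$ with $P_j\in\Pi_{i_j}$.

\subsection{Reduction to the center direction}
The center dynamics along a word depends on the later symbols through $z$.
We remove this dependence by following curves in the $z$-direction instead of points.

A \emph{state} is a smooth map $\gamma=(\gamma^x,\gamma^y):\RR^p\times B^1(1)\to B^l(1)\times\RR^p$
such that
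\[
\gamma^y(t,0)=t,\qquad \|D\gamma^x\|_{C^2}+\|\partial_z\gamma\|_{C^3}\leq\sqrt\eps .
\]
We regard it as the family of curves $z\mapsto(\gamma(t,z),z)$, and call $t$ the \emph{label}.
The \emph{flat state at $x$} is $\gamma(t,z)=(x,t)$. Put
\[
\dist(\gamma,\gamma')=\|\gamma^x-\gamma'^x\|_{C^2}+\|\partial_z\gamma-\partial_z\gamma'\|_{C^2}.
\]
Given a state $\gamma$ and a symbol $i$, let $z=h(t,\bz)$ be the solution of
$z=H_i(\gamma(t,z),\bz)$. It exists and is unique, since the right-hand side is a contraction in $z$.
Define $\hat\gamma$, the \emph{center map} $\vphi$, and the \emph{image} $\bar\gamma$ by
\[
\hat\gamma(t,\bz)=F_i(\gamma(t,h(t,\bz)),\bz),\qquad
\vphi(t)=\hat\gamma^y(t,0),\qquad
\bar\gamma(\vphi(t),\bz)=\hat\gamma(t,\bz).
\]

\begin{lemma}
\label{lemma:state}
\begin{enumerate}
\item The map $\vphi$ is a diffeomorphism with $\|\vphi-g_i\|_{C^3}=O(\sqrt\eps)$. The maps
$h-c_i$, $\bar\gamma^x-c_ie_1$, and $\partial_z\bar\gamma$ are $O(\eps)$ in $C^3$. In particular,
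$\bar\gamma$ is a state.
\item For two states and the same symbol,
\[
\|\vphi-\vphi'\|_{C^2}=O(\dist(\gamma,\gamma')),\qquad
\dist(\bar\gamma,\bar\gamma')=O(\eps\dist(\gamma,\gamma')).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Integration in $z$ shows that $\gamma^y-t$ is $O(\sqrt\eps)$ in $C^3$. By \eqref{eqn:close}, the maps
$h-c_i$ and $\hat\gamma^x-c_ie_1$ are $O(\eps)$ in $C^3$, and $\vphi-g_i$ is $O(\sqrt\eps)$ in $C^3$.
So $\vphi$ is a diffeomorphism. Moreover,
\[
\partial_{\bz}h=(1-D_{x,y}H_i\,\partial_z\gamma)^{-1}\partial_{\bz}H_i,\qquad
\partial_{\bz}\hat\gamma=D_{x,y}F_i\,\partial_z\gamma\,\partial_{\bz}h+\partial_{\bz}F_i .
\]
Both are $O(\eps)$ in $C^3$, because $DH_i$ and $\partial_{\bz}F_i$ are. Composing with
$\vphi^{-1}$ gives (1).

For (2), note that $\|\gamma-\gamma'\|_{C^2}=O(\dist(\gamma,\gamma'))$. Composition is Lipschitz
in the $C^2$-norm, with a constant proportional to the $C^3$-norm of the outer map. This gives the
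estimate for $\vphi$. In the formulas for $h-c_i$, $\hat\gamma^x-c_ie_1$, and $\partial_{\bz}\hat\gamma$, each term contains
a factor which is $O(\eps)$ in $C^3$. Hence their differences are $O(\eps\dist(\gamma,\gamma'))$ in $C^2$.
The same holds after composing with $\vphi^{-1}$ and $\vphi'^{-1}$, by the bounds in (1).
\end{proof}

An initial state $\gamma_0$ and a word $w$ of length $n$ thus give states $\gamma_j$ and center
maps $\vphi_j$. The map $\vphi_j$ depends only on $\gamma_0$ and $i_0,\dots,i_j$. Put
$\vphi_{j,k}=\vphi_{k-1}\circ\dots\circ\vphi_j$. If a sequence following $w$ starts on the curve of
$\gamma_0$ with label $t_0$, then
\[
(x_j,y_j)=\gamma_j(t_j,z_j),\qquad t_j=\vphi_{0,j}(t_0),\qquad z_j=h_j(t_j,z_{j+1}).
\]
Take for $\gamma_0$ the flat state at $x$. We see that there is a unique sequence following $w$
with $(x_0,y_0,z_n)=(x,y,\bz)$. We write $G_w=(F_w,H_w)$ for the map
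$(x,y,\bz)\mapsto(x_n,y_n,z_0)$. Then
\begin{equation}
\label{eqn:Fw}
F_w(x,y,\bz)=\gamma_n(\vphi_{0,n}(y),\bz).
\end{equation}

\begin{lemma}
\label{lemma:holonomy}
There is $\vartheta=O(\sqrt\eps)$ with the following property. Apply the same word of length $n$ to two
states $\gamma_0,\gamma_0'$, and put $\eta_j=\vphi_{0,j}^{-1}\circ\vphi'_{0,j}$. Then
$\dist(\gamma_j,\gamma_j')\leq\vartheta^j$ for $j\geq1$, and each of
\[
\|\vphi_j-\vphi'_j\|_{C^2},\qquad\|\eta_{j+1}-\eta_j\|_{C^2},\qquad
\|\vphi'_{0,j}-\vphi_{0,j}\circ\eta_n\|_{C^0}
\]
is at most $\vartheta^{j+1}$.
\end{lemma}
\begin{proof}
The estimates for the states and for $\vphi_j-\vphi_j'$ follow from Lemma \ref{lemma:state}. We have
\[
\eta_{j+1}=\vphi_{0,j}^{-1}\circ(\vphi_j^{-1}\circ\vphi_j')\circ\vphi_{0,j}\circ\eta_j .
\]
The derivatives of $\vphi_{0,j}^{\pm1}$ of orders one to three are at most $C^j$, with $C=O(1)$.
Multiplying $\vartheta$ by a constant, we obtain the estimate for $\eta_{j+1}-\eta_j$ by induction. The last
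estimate follows in the same way from $\vphi'_{0,j}=\vphi_{0,j}\circ\eta_j$.
\end{proof}

\subsection{Higher derivatives}
Only four derivatives of $f$ are assumed to be close to those of $f_0$. The next lemma
controls the others along words with small total distortion.

\begin{lemma}
\label{lemma:smooth}
Let $w$ be a word of length $n$. Let $\rho_0,\dots,\rho_n>0$ satisfy
$2/3\leq\rho_{j+1}/\rho_j\leq3/2$ and $\sum\rho_j\leq K$. Suppose that, for the flat state at $x$, the
labels $t_j=\vphi_{0,j}(y)$ satisfy
\begin{equation}
\label{eqn:distortion}
\|D\vphi_{j,k}(t_j)\|\leq K\rho_k/\rho_j\qquad(j\leq k).
\end{equation}
Then, at $(x,y,\bz)$, the derivatives of order $r\geq1$ of $F_w$ and $H_w$ with respect to
$(x/\rho_0,y/\rho_0,\bz/\rho_n)$ are at most $C\rho_n$ and $C\rho_0$ respectively. The constant $C$
depends only on $d$, $r$, $K$, and bounds for the derivatives of the $G_i$ of orders $1,\dots,r$.
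\end{lemma}
\begin{proof}
We prove by induction on $r$ that each derivative $\delta P_j$ of $P_j$ of order $r$ is at most
$C\rho_j$. Differentiating \eqref{eqn:orbit}, we see that $\delta P_j$ solves the linearized equations with
an inhomogeneous term $b_j$. This term is a sum of products of at least two derivatives of lower order,
so $\|b_j\|\leq C\rho_j^2$. The boundary values $(\delta x_0,\delta y_0)$ and $\delta z_n$ are at most
$\rho_0$ and $\rho_n$.

At time $j$ use the coordinates $(\xi,t,z)$ given by $(x,y)=\gamma_j(t,z)+(\xi,0)$. The condition
$\xi=0$ is preserved along the word, and on this set $t_{j+1}=\vphi_j(t_j)$. So the linearized equations become
\begin{align*}
\delta\xi_{j+1}&=O(\eps)\,\delta\xi_j+O(\|b_j\|),\\
\delta t_{j+1}&=D\vphi_j(t_j)\,\delta t_j+O(\|\delta\xi_j\|+\|b_j\|),\\
\delta z_j&=O(\eps)(\delta\xi_j,\delta t_j,\delta z_{j+1})+O(\|b_j\|).
\end{align*}
The first equation gives $\|\delta\xi_j\|\leq C(4^{-j}\rho_0+\rho_j^2)$. The second and
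\eqref{eqn:distortion} give
\[
\|\delta t_k\|\leq C\rho_k\Bigl(1+\sum_{j<k}\bigl(4^{-j}\rho_0/\rho_j+\rho_j\bigr)\Bigr)\leq C'\rho_k .
\]
Solving the third equation backward from $j=n$, we obtain $|\delta z_j|\leq C''\rho_j$.
\end{proof}

\subsection{Quadratic vector fields}
A \emph{control} is a piecewise constant family $q=(q_s)_{0\leq s\leq T}$ of homogeneous quadratic
vector fields on $\RR^p$ whose coefficients are at most $\tau/2$ in absolute value. We denote by
$\Phi_q$ its time-$T$ map, where it is defined.

\begin{lemma}
\label{lemma:Lie}
Let $\Phi$ be the time-one map of a smooth time-dependent vector field supported in a compact subset of
$\RR^p\setminus\{0\}$. On any compact set, $\Phi$ is a $C^\infty$-limit of maps $\Phi_q$.
\end{lemma}
\begin{proof}
The bound on the coefficients can always be met by a change of time. Consider the polynomial
vector fields whose local flows, for both signs of time, are such limits on compact subsets of their
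domains. By the product formulas for the flows of a sum and of a bracket, they form a Lie algebra
$\mathfrak L$. It contains the homogeneous quadratic fields.

Suppose that $\mathfrak L$ contains all homogeneous fields of degree $n\geq2$. Consider
$y^\alpha\partial_i$ with $|\alpha|=n+1$. If $\alpha_k\geq1$ for some $k\neq i$, put
$\beta=\alpha-e_k$. Then
\[
[y_jy_k\partial_j,\;y^\beta\partial_i]=(\beta_j-\delta_{ij})\,y^\alpha\partial_i .
\]
The coefficient is non-zero for some $j$, since $|\beta|\geq2$. Otherwise $y^\alpha=y_i^{n+1}$. As
$p\geq2$, we can take $k\neq i$, and
\[
[y_i^2\partial_k,\;y_i^{n-1}y_k\partial_i]=y_i^{n+1}\partial_i-2y_i^ny_k\partial_k .
\]
The last field belongs to the first case. Hence $\mathfrak L$ contains all polynomial fields with zero
$1$-jet at the origin. On a large cube, these approximate in $C^\infty$ any field which vanishes near the
origin. It remains to approximate the given field by one which is piecewise constant in time.
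\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
We work with diffeomorphisms $\Phi$ whose isotopy is supported in $4e_1+\Int B^p(3)$. This cube
avoids the origin, so Lemma \ref{lemma:Lie} applies. At the end we translate the coordinate $Y$ by $4e_1$.

\medskip
\noindent\emph{Step 1: the word.}
Fix a control $q$ such that $\Phi_q$ is defined on $B^p(11)$ and is close to $\Phi$ there. For a large
integer $m$, put $\rho=(2/3)^m$, $L=\lceil T/\rho\rceil$, $a=m+L$, and $n=a+m$. We take
\[
\lambda_j=2/3\quad(0\leq j<m),\qquad\lambda_j=1\quad(m\leq j<a),\qquad\lambda_j=3/2\quad(a\leq j<n),
\]
and put $\rho_j=\lambda_0\cdots\lambda_{j-1}$. Then $\rho_0=\rho_n=1$, $\rho_j=\rho$ for
$m\leq j\leq a$, and $\sum\rho_j\leq T+7$.

Start from the flat state at $0$. Put $o_j=\vphi_{0,j}(0)$ and $A_j=D\vphi_{0,j}(0)$, and rescale the
center maps:
\[
\psi_j(Y)=A_{j+1}^{-1}\bigl(\vphi_j(o_j+A_jY)-o_{j+1}\bigr).
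\]
Let $\rho_jQ_j$ be the quadratic part of $\psi_j$ at $0$. For $m\leq j\leq a$ put
$S_j=\sum_{m\leq k<j}(Q_k-q_{(k-m)\rho})$.

We choose the polynomial $\sigma$ of the $j$-th symbol inductively so that all coefficients of
\begin{equation}
\label{eqn:feedback}
o_j,\qquad \rho_j^{-1}A_j-I,\qquad S_j
\end{equation}
lie in $[-2\tau,2\tau]$. Suppose that this holds at time $j$. Since $\sqrt\eps\leq\tau^2$, Lemma
\ref{lemma:state} gives, for any choice of $\sigma$,
\begin{gather*}
o_{j+1}=\lambda_j(o_j+\tau\sigma_0)+O(\tau^2),\qquad
\rho_{j+1}^{-1}A_{j+1}=\rho_j^{-1}A_j+\tau\sigma_1+O(\tau^2),\\
Q_j=\tau\sigma_2+O(\tau^2).
\end{gather*}
We give each coefficient of $\sigma_0,\sigma_1,\sigma_2$ the sign opposite to that of the corresponding
coefficient in \eqref{eqn:feedback}. We take the sign $+$ if that coefficient is zero, and for $\sigma_2$ when
$\lambda_j\neq1$. As $\lambda_j\leq3/2$ and the coefficients of $q$ are at most $\tau/2$, the bounds hold at time $j+1$.
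This defines a word $w$. Its first $m$ symbols form an initial part $\omega_m$ of an infinite word $\omega$
which depends only on $f$.

We will verify \eqref{eqn:distortion} as follows. Apply a part of $w$, beginning at time $j_0$, to
another state, and let $t'_j$ be a sequence of labels for it. By Lemma \ref{lemma:holonomy},
\[
A_{j+1}^{-1}D\vphi'_j(t'_j)A_j=I+O(\|t'_j-o_j\|+\vartheta^{j-j_0+1}).
\]
Consequently,
\begin{equation}
\label{eqn:criterion}
\text{a bound for }\textstyle\sum_j\|t'_j-o_j\|\text{ gives a bound for $K$ in \eqref{eqn:distortion}.}
\end{equation}

\medskip
\noindent\emph{Step 2: the limit as $m\to\infty$.}
By Taylor's formula,
\[
\psi_j(Y)=Y+\rho_jQ_j(Y)+O(\rho_j^2\|Y\|^3).
\]
Since $D^2\vphi_j=O(\tau)$, we also have $\psi_j-\id=O(\tau\rho_j)$ in $C^1$ on $B^p(13)$. Hence all
partial compositions of the $\psi_j$ within the first $m$ steps, or within the last $m$ steps, are
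$O(\tau)$-close to the identity in $C^1$ on $B^p(12)$. Moreover, $\psi_{m-1}\circ\dots\circ\psi_0$
converges uniformly on $B^p(12)$ to a map $\psi_\infty$.

For $m\leq j<a$, let $Y_{j+1}=\psi_j(Y_j)$ and $\tilde Y_j=Y_j-\rho S_j(Y_j)$. As long as $Y_j$
stays in a fixed compact set,
\[
\tilde Y_{j+1}=\tilde Y_j+\rho\,q_{(j-m)\rho}(\tilde Y_j)+O(\rho^2),
\]
with a constant depending on that set. This is Euler's scheme for $q$. Therefore
$\psi_{a-1}\circ\dots\circ\psi_m\to\Phi_q$ uniformly on $B^p(11)$, and the $Y_j$ stay in a compact set
which depends only on $q$.

Compare the flat state at $x$ (the primed one) with the flat state at $0$. Let $\eta^x$ be the limit of
the maps $\eta_j$ of Lemma \ref{lemma:holonomy} along $\omega$. On $B^l(1)\times B^p(10)$ put
\[
\In(x,y)=\psi_\infty(\eta^x(y))=y+O(\tau),\qquad
\zeta(x,y)=\lim_{m\to\infty}H_{\omega_m}(x,y,0).
\]
The second limit exists because each $h_j$ is $O(\eps)$-Lipschitz in its last variable. For the same reason
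$H_w\to\zeta$, and $\zeta$ is $O(\eps)$-close to a constant. On $B^p(12)\times B^1(1)$ put
\[
V(Y,\bz)=\gamma_n\bigl(o_n+A_n\,\psi_{n-1}\circ\dots\circ\psi_a(Y),\;\bz\bigr)
=(c_{i_{n-1}}e_1,Y)+O(\tau).
\]
By \eqref{eqn:Fw} and Lemma \ref{lemma:holonomy}, uniformly on $B^l(1)\times B^p(10)\times B^1(1)$,
\begin{equation}
\label{eqn:limit}
G_w(x,y,\bz)=\bigl(V(\Phi_q(\In(x,y)),\bz),\;\zeta(x,y)\bigr)+o(1)\qquad(m\to\infty).
\end{equation}
The labels of these sequences satisfy $\|t'_j-o_j\|\leq C\rho_j$. Here $C\leq13$ in the first and last $m$
steps, and $C$ depends on $q$ in the middle part. Thus, for large $m$, the sequences are orbits of $f$,
and $G_w$ is a cross map of $f^n$.

\medskip
\noindent\emph{Step 3: smoothness.}
By \eqref{eqn:criterion} and Lemma \ref{lemma:smooth}, the maps $G_w$ form a bounded sequence for
fixed $q$. We next bound the factors in \eqref{eqn:limit} independently of $q$.

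By \eqref{eqn:Fw}, $\In(x,y)$ is the limit of $A_m^{-1}(F^y_{\omega_m}(x,y,0)-o_m)$. Lemma
\ref{lemma:smooth}, applied to $\omega_m$, shows that $\In$ and $\zeta$ are smooth and have $C^3$-norm $O(1)$.

Let $w'$ be the word formed by the last $m$ symbols of $w$. Apply it to $\gamma_a$ and to the flat state
at $0$ (the primed one), and let $\eta=\eta_m$ be the map of Lemma \ref{lemma:holonomy}. Let $\alpha$ be the
affine part at $Y=0$ of $Y\mapsto\eta^{-1}(o_a+A_aY)$. Since $\eta$ is $C^2$-close to the identity, we have
$D\alpha=O(\rho)$ and
\[
\eta(\alpha(Y))=o_a+A_a(Y+O(\rho))\qquad(\|Y\|\leq11).
\]
Define
\[
\Out(Y,\bz)=F_{w'}(0,\alpha(Y),\bz)\qquad\text{on }B^p(11)\times B^1(1).
\]
By \eqref{eqn:Fw} and Lemma \ref{lemma:holonomy}, $\Out=V+O(\rho)$. The same lemma shows that the labels
$t'_j$ starting from $\alpha(Y)$ at time $a$ satisfy $\|t'_j-o_j\|\leq O(\rho_j)+\vartheta^{j-a+1}$. So Lemma
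\ref{lemma:smooth} applies to $w'$ with $K=O(1)$. Hence all the maps $\Out$, for all controls and all large $m$, lie in one
bounded set, and their $C^3$-norms are $O(1)$. Let $\cO$ be the closure of the set of these maps. It is
$C^\infty$-compact. By interpolation, $\In$, $\zeta$, and each element of $\cO$ are $O(\tau^{1/3})$-close in $C^2$ to
$y$, a constant, and some $(c_ie_1,Y)$ respectively.

We may replace $V$ by $\Out$ in \eqref{eqn:limit}. The remainder is then bounded, so it tends to zero in $C^\infty$.
Now let $\Phi_q\to\Phi$ by Lemma \ref{lemma:Lie}, choose $m$ large for each $q$, and pass to a
subsequence. We obtain words whose cross maps converge in $C^\infty$ to
\begin{equation}
\label{eqn:factor}
\bigl(\Out(\Phi(\In(x,y)),\bz),\;\zeta(x,y)\bigr)\qquad\text{for some }\Out\in\cO .
\end{equation}
For finitely many maps $\Phi_i$, we can use a common $T$, by extending the controls by zero, and a common $m$.
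The words then have equal lengths.

\medskip
\noindent\emph{Step 4: a common chart.}
For $\Out\in\cO$ and $Y\in B^p(9)$, solve the equations
\[
(x,y)=\Out(Y,z),\qquad z=\zeta(x,y),
\]
and put $\Theta_{\Out}(Y)=\In(x,y)$. The solution is unique and non-degenerate. The maps $\Theta_{\Out}$ form a
$C^\infty$-compact set and are $O(\tau^{1/3})$-close to the identity in $C^2$.

Fix one sequence of words for $\Phi=\id$, with limit given by $\Out_0\in\cO$. Append these words to those
found for $\Phi$. By the implicit function theorem, the cross maps of the concatenations converge to \eqref{eqn:factor} with
$\Out(\Phi(\cdot),\bz)$ replaced by $\Out_0(\Theta_{\Out}(\Phi(\cdot)),\bz)$. Put
\[
\Out_*(Y,\bz)=\Out_0(\Theta_{\Out_0}^{-1}(Y),\bz),\qquad E=\Theta_{\Out_0}\circ\Theta_{\Out}.
\]
Then $\Theta_{\Out_*}=\id$, and the limit is
\begin{equation}
\label{eqn:factor2}
\bigl(\Out_*(E\circ\Phi(\In(x,y)),\bz),\;\zeta(x,y)\bigr).
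\end{equation}
The maps $E$ range over a compact set which depends only on $f$.

The set of points $(\Out_*(Y,z),z)$ is a graph $x=\xi(y,z)$. Put
\[
X=x-\xi(y,z),\qquad Z=z-\zeta(x,y).
\]
Then $(X,\In,Z)$ is a chart which is $C^1$-close to a translation. On $\{X=0\}$, the parameter $Y$ of
$\Out_*$ is a function $\ell(\In,Z)$. Since $\Theta_{\Out_*}=\id$, we have $\ell(\cdot,0)=\id$. Define the
coordinate $Y$ on the whole chart by $Y=\ell(\In,Z)$. It equals $\In$ on $\{Z=0\}$, and it equals the parameter of $\Out_*$ on
$\{X=0\}$. The chart $(X,Y,Z)$ covers $B^l(1/3)\times B^p(8)\times B^1(1/3)$.

In this chart, the relation between a point and its image which is defined by \eqref{eqn:factor2} reads
\[
Z=0,\qquad\bar X=0,\qquad\bar Y=E\circ\Phi(Y).
\]
The corresponding parts of the graphs of the iterates of $f$ converge to this submanifold in $C^\infty$.
So they are given by cross maps in the new chart, and these converge to $[E\circ\Phi]$.
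Translate $Y$ by $4e_1$ and restrict $E$ to $B^p(3)$. For small $\tau$, each $E$ is an $\eps_0$-error.
Finally, distinct words of equal length give disjoint sources, because the boxes $\Pi_i$ are disjoint. \qed

\section{Robustly universal dynamics}
\label{sec:universal}

\subsection{Correction of an unknown error}
In the next lemma, $\Phi$ is chosen before $E$.

\begin{lemma}
\label{lemma:correct}
For $p\geq2$ there exist $\eps_0>0$ and $k\geq2$ with the following property. For any
$0<\delta\leq\eps_0$ and $\Phi'\in\cD$, there exists $\Phi\in\cD$ such that every $\delta$-error $E$
admits a $(\delta/2)$-error $E'$ and a homothety $A$ with
\[
A^{-1}\circ(E\circ\Phi)^k\circ A=E'\circ\Phi'\qquad\text{on }B^p(3).
\]
The first $k$ iterates of $A(B^p(3))$, including this set itself, lie in $B^p(1)$. For each $r\geq3$,
\begin{equation}
\label{eqn:higher}
\|D^rE'\|\leq\tfrac12\|D^rE\|+C_r,
\end{equation}
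where $C_r$ depends only on $p$, $r$, and a bound for $\|E\|_{C^{r-1}}$.
\end{lemma}
\begin{proof}
Let $R_0=I,R_1,\dots,R_{k-1}$ be the diagonal matrices with entries $\pm1$ and determinant $1$. Since
$p\geq2$, we have $\sum R_j=0$. Put
\[
\ell_j(Y)=10je_1+R_jY,\qquad D_j=\ell_j(B^p(4)),
\]
and let $\ell_k=\ell_0$, $R_k=R_0$. The cubes $D_j$ are disjoint and lie in $B^p(10k)$. Define a map
$\Phi_0$ which permutes them cyclically, by
\[
\Phi_0=\ell_1\circ\Phi'\ \text{ on }D_0,\qquad
\Phi_0=\ell_{j+1}\circ\ell_j^{-1}\ \text{ on }D_j\quad(1\leq j<k).
\]
We will choose small constants $\theta$, $\rho$, $\eps_0$ in this order, depending only on $p$. Let
$L_1,\dots,L_N$ be a $\theta\delta$-dense subset of the ball of matrices of norm at most $\delta$. The number $N$
depends only on $p$ and $\theta$. Put $A_i(Y)=\rho(30kie_2+Y)$. The cubes $A_i(B^p(11k))$ are disjoint, and they
lie in $B^p(1/2)$ if $\rho$ is small. By Lemma \ref{lemma:paste}, there exists $\Phi\in\cD$ such that
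\[
\Phi=A_i\circ(I+L_i)^{-1}\circ\Phi_0\circ A_i^{-1}\quad\text{on }A_i\Bigl(\bigcup_jD_j\Bigr)
\qquad(1\leq i\leq N).
\]

Let $E$ be a $\delta$-error. Choose $i$ with $\|DE(0)-I-L_i\|\leq\theta\delta$, and put $A=A_i$. On
$\bigcup D_j$ we have
\[
A^{-1}\circ E\circ\Phi\circ A=\tilde E\circ\Phi_0,\qquad
\tilde E=A^{-1}\circ E\circ A\circ(I+L_i)^{-1}.
\]
Write $\tilde E=\id+b+e$, where $b=\tilde E(0)$. Then $\|b\|\leq\delta/\rho$. On $B^p(10k)$ we have
$D\tilde E-I=O((\theta+N\rho)\delta)$ and $D^2\tilde E=O(\rho\delta)$. Hence
\[
\|e\|_{C^2}=O((\theta+N\rho)\delta).
\]
If $\eps_0$ is small, $\tilde E$ moves points by less than $1/k$. So the orbit of each point of $B^p(3)$ under
$\tilde E\circ\Phi_0$ passes through $D_0,D_1,\dots,D_{k-1},D_0$ in turn. Thus
$(\tilde E\circ\Phi_0)^k=E'\circ\Phi'$ on $B^p(3)$, where
\[
E'=\tilde E_k\circ\dots\circ\tilde E_1,\qquad
\tilde E_j=\ell_j^{-1}\circ\tilde E\circ\ell_j=\id+R_jb+R_j\,e\circ\ell_j .
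\]
The translations $R_jb$ add up to zero. Therefore $\|E'-\id\|_{C^2}=O(\|e\|_{C^2})$. This is at most
$\delta/2$ if first $\theta$ and then $\rho$ are small.

Finally, $\|D^r\tilde E_j\|\leq2^r\rho^{r-1}\|D^rE\|$ and $\|D\tilde E_j\|\leq2$. By the chain rule,
\[
\|D^rE'\|\leq k\,2^{(k+1)r}\rho^{r-1}\|D^rE\|+C_r .
\]
For small $\rho$, the coefficient is at most $1/2$ for all $r\geq3$.
\end{proof}

\subsection{Proof of Theorem A}
We first pass from cross maps to invariant disks.

\begin{lemma}
\label{lemma:center}
Let $\Psi$ be a compactly supported diffeomorphism of $\RR^p$, and let $r\geq1$. Suppose that cross
maps $G_\nu$ of diffeomorphisms $g_\nu$ converge to $[\Psi]$ in $C^\infty$ on
$B^l(1/4)\times B^p(3)\times B^1(1/4)$. Then, for large $\nu$, there exist $C^r$ graphs
$\iota_\nu(Y)=(\xi_\nu(Y),Y,\zeta_\nu(Y))$ and maps $\Psi_\nu$ such that $\Psi_\nu\to\Psi$ in $C^r$ and
$g_\nu\circ\iota_\nu=\iota_\nu\circ\Psi_\nu$ on $B^p(2)$.
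\end{lemma}
\begin{proof}
Cut off $G_\nu-[\Psi]$ outside $B^p(2)$ in the variable $Y$. This gives a map
$G=(G^X,G^Y,G^Z)$ defined for all $Y\in\RR^p$. Consider the pairs $(\xi,\zeta):\RR^p\to\RR^l\times\RR$ whose
$C^r$-norm, and the Lipschitz constant of whose $r$-th derivative, are at most $1/4$. They form a complete
space for the uniform distance. For such a pair, the equation $\bar Y=G^Y(\xi(Y),Y,\zeta(\bar Y))$ defines a
diffeomorphism $\bar Y=\Psi'(Y)$. It tends to $\Psi$ in $C^r$ as $\nu\to\infty$, uniformly in the pair, and its
$r$-th derivative is uniformly Lipschitz. Define a new pair by
\[
\xi'(\bar Y)=G^X(\xi(Y),Y,\zeta(\bar Y)),\qquad\zeta'(Y)=G^Z(\xi(Y),Y,\zeta(\bar Y)).
\]
Since $G^X$ and $G^Z$ tend to zero in $C^{r+1}$, this operation is a contraction of the space into itself for
large $\nu$. Its fixed point is the required graph.
\end{proof}

For each $2\leq p\leq d-2$, take the open set given by Theorem \ref{thm:key}. We choose $\eps_0$ small enough for
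Lemma \ref{lemma:correct} and for Section \ref{sec:tangency}, and we use disjoint balls for different $p$.
Let $\cU$ be the intersection of these open sets. It is non-empty.

Fix $f\in\cU$, $p$, $r$, and an orientation preserving embedding of $B^p(1)$ into $\RR^p$. After conjugation by a
homothety, it becomes an embedding of a small cube $B^p(s)$ into $B^p(1)$. By Lemma \ref{lemma:paste}, it extends
to some $\Psi\in\cD$.

For $J\geq1$, put $\Phi^{(J)}=\Psi$. Define $\Phi^{(J-1)},\dots,\Phi^{(0)}$ in this order, applying Lemma
\ref{lemma:correct} to $\Phi'=\Phi^{(j+1)}$ and $\delta=2^{-j}\eps_0$. Then every $E\in\cE$ admits a
$2^{-J}\eps_0$-error $E^{(J)}$ and a homothety $A$ such that
\begin{equation}
\label{eqn:renorm}
A^{-1}\circ(E\circ\Phi^{(0)})^{k^J}\circ A=E^{(J)}\circ\Psi\qquad\text{on }B^p(3),
\end{equation}
and the orbits involved stay in $B^p(1)$. Use \eqref{eqn:higher} and induction on the order of the derivative.
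Since $\cE$ is bounded, the maps $E^{(J)}$, for all $J$ and all $E\in\cE$, form a bounded set. By interpolation,
$E^{(J)}\to\id$ in $C^r$, uniformly in $E\in\cE$. Fix $J$ so large that $E^{(J)}\circ\Psi$ is as close to $\Psi$
in $C^r$ as required, for every $E\in\cE$.

Now apply Theorem \ref{thm:key} to $\Phi^{(0)}$. It gives $E\in\cE$ and cross maps of $f^{n_\nu}$ converging to
$[E\circ\Phi^{(0)}]$. By Lemma \ref{lemma:paste}, $E\circ\Phi^{(0)}$ extends from $B^p(3)$ to a compactly supported
diffeomorphism of $\RR^p$. Lemma \ref{lemma:center} and \eqref{eqn:renorm} then show that
\[
(\iota_\nu\circ A)^{-1}\circ f^{k^Jn_\nu}\circ(\iota_\nu\circ A)\to E^{(J)}\circ\Psi
\qquad\text{in $C^r$ on }B^p(s).
\]
Rescaling $B^p(s)$ to $B^p(1)$, we obtain the required renormalized iterations. \qed

\section{Robust homoclinic tangency of every order}
\label{sec:tangency}
In this section we prove Theorem B. Fix $f\in\cU$, $c$, $n$, and $R$. We use the chart and the set $\cE$ of Theorem
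\ref{thm:key} for $p=2c$, and write $Y=(u,v)\in\RR^c\times\RR^c$.

\subsection{A covering property for jets}
Let $P:B^c(2)\to\RR^c$ be smooth with $\|P\|,\|DP\|\leq1/10$. By Lemma \ref{lemma:paste}, there exist
$\Phi_P,\Phi_\sharp\in\cD$ such that
\begin{align*}
\Phi_P(u,v)&=\bigl(u/4,\;4(v-P(u))\bigr)&&\text{if }\|u\|\leq2,\ \|v-P(u)\|\leq1/2,\\
\Phi_\sharp(u,v)&=(-v,u)&&\text{on }B^{2c}(2).
\end{align*}
For $E\in\cE$, we can solve the equation $(\bar u,\bar v)=E\circ\Phi_P(u,v)$ for $(\bar u,v)$ as a function of
$(u,\bar v)\in B^{2c}(1)$. Uniformly in $P$,
\begin{equation}
\label{eqn:hyp}
(\bar u,v)=\bigl(u/4,\;\bar v/4+P(u)\bigr)+O(\eps_0)\qquad\text{in }C^1 .
\end{equation}
In this section $\Phi_0$ denotes $\Phi_P$ for $P=0$. The map $E\circ\Phi_0$ has a saddle whose local unstable manifold is
$O(\eps_0)$-close to $\{u=0\}$ in $C^1$. For $E'\in\cE$, the image of this manifold under $E'\circ\Phi_\sharp$
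contains a graph $v=\phi_{E,E'}(u)$ over $B^c(1/2)$, and $\|\phi_{E,E'}\|_{C^1}=O(\eps_0)$. Since $\cE$ is compact, these
functions form a bounded set.

Consider the space of $n$-jets $(u_0,j^n\phi(u_0))$ of graphs $v=\phi(u)$. A local diffeomorphism acts on the
jets whose images are again graphs. For $K>0$, let $\cK$ be the compact set given by
\[
\|u_0\|\leq1/2,\qquad\|\phi(u_0)\|,\ \|D\phi(u_0)\|\leq1/40,\qquad
\|D^j\phi(u_0)\|\leq K\quad(2\leq j\leq n).
\]

\begin{lemma}
\label{lemma:cover}
For large $K$, there exist a compact set $\cK'\subset\Int\cK$, functions $P_1,\dots,P_N$ as above, and compact sets
$V_1,\dots,V_N$ of jets such that
\begin{enumerate}
\item the interiors of the $V_i$ cover $\cK$,
\item $E\circ\Phi_{P_i}$ maps $V_i$ into $\cK'$ for all $i$ and all $E\in\cE$,
\item $\cK'$ contains the jet of $\phi_{E,E'}-R$ at $0$ for all $E,E'\in\cE$.
\end{enumerate}
\end{lemma}
\begin{proof}
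Consider the jets in (3), together with the jets of $E(\{v=0\})$ at the points $E(u,0)$, for $E\in\cE$ and
$\|u\|\leq1/8$. They form a relatively compact set, and their terms of order zero and one are $O(\eps_0)$. So for
large $K$ they lie in the interior of a compact set $\cK'\subset\Int\cK$.

Every jet in $\cK$ is the jet of some $P$ with $\|P\|,\|DP\|\leq1/10$. Indeed, its affine part satisfies these bounds
strictly on $B^c(2)$, and the other terms become $C^1$-small when cut off close to $u_0$. The map $\Phi_P$ sends this jet
to the jet of $\{v=0\}$ at $u_0/4$. Since $\cE$ is compact, a neighborhood of the jet is mapped into $\cK'$ by
$E\circ\Phi_P$ for all $E\in\cE$. It remains to take a finite subcover.
\end{proof}

\subsection{Proof of Theorem B}
Apply Theorem \ref{thm:key} to $\Phi_0,\Phi_{P_1},\dots,\Phi_{P_N},\Phi_\sharp$. We denote the limit maps by
$\Psi_0,\Psi_1,\dots,\Psi_N,\Psi_\sharp$, so that $\Psi_0=E_0\circ\Phi_0$ and
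$\Psi_\sharp=E_\sharp\circ\Phi_\sharp$. Fix a large $\nu$, and let $g$ be a diffeomorphism sufficiently
$C^{n+1}$-close to $f$. Then $g^{n_\nu}$ has cross maps $G_i$, for $i\in\{0,\dots,N,\sharp\}$, which are as close to
$[\Psi_i]$ in $C^{n+1}$ as we wish.

\medskip
\noindent\emph{The basic set.}
Put $\mathbb B=B^l(1/4)\times B^{2c}(1)\times B^1(1/4)$. By \eqref{eqn:hyp}, each $G_i$ with $0\leq i\leq N$ can be
rewritten as a map
\begin{equation}
\label{eqn:contraction}
(X,u,\bar v,\bar Z)\mapsto(\bar X,\bar u,v,Z)
\end{equation}
of $\mathbb B$ into its interior, with Lipschitz constant at most $2/5$. After removing repetitions, these branches have
disjoint sources. They define a horseshoe $\Lambda_0(g)$ of $g^{n_\nu}$. Its local stable manifolds are graphs
$(v,Z)=\beta(X,u)$, with $\|D\beta\|\leq1$ and uniformly bounded $C^n$-norms.

The union of the iterates of $\Lambda_0(f)$ is a zero-dimensional transitive hyperbolic set of $f$. Every
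zero-dimensional hyperbolic set is contained in a locally maximal one \cite{An10}. By the spectral decomposition,
$\Lambda_0(f)$ is therefore contained in a basic set $\Lambda$. The continuation of $\Lambda$ contains $\Lambda_0(g)$.

Take the local unstable manifold of the fixed point of the branch $G_0$, and map it by the branch $G_\sharp$. The image is a
part of an unstable manifold of $\Lambda_0(g)$. It contains a graph
\[
S=\{(X,v)=\Gamma(u,Z)\},\qquad\|u\|\leq1/4,\ |Z|\leq1/4,
\]
where $\Gamma$ is $C^{n+1}$-close to $(0,\phi_{E_0,E_\sharp}(u))$. Let $S'$ be the graph of
$\Gamma(u,Z)-(0,R(u))$ near $u=0$.

\medskip
\noindent\emph{A jet with bounded orbit.}
Consider the $n$-jets of $c$-dimensional submanifolds which are graphs $u\mapsto(X(u),v(u),Z(u))$. We write such a jet as
$(\hat X,\hat Y,\hat Z)$. Here $\hat Y=(u_0,j^nv(u_0))$, and $\hat X$, $\hat Z$ are the Taylor coefficients of $X$, $Z$ at
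$u_0$. By the implicit function theorem, $G_i$ induces a cross map $\hat G_i$ for the action of $g^{n_\nu}$ on these jets.
It is defined for $\hat Y$ near $V_i$, with the other two arguments of norm at most $1/4$. Its coordinates depend on the derivatives of
$G_i$ up to order $n$. So it is $C^1$-close to $[\hat\Psi_i]$, where $\hat\Psi_i$ is the action of $\Psi_i$ on jets.

Fix $0<\delta<1$ smaller than the Lebesgue number of the cover in Lemma \ref{lemma:cover}. Call a graph
$\hat Z\mapsto(\hat X,\hat Y)$ over $\{\|\hat Z\|\leq1/4\}$ \emph{admissible} if it is $\delta$-Lipschitz,
$\|\hat X\|\leq1/4$, and $\hat Y\in\cK$. The $\hat Y$-values of an admissible graph lie in one $V_i$. Since $\hat G_i$ is $C^1$-close to
$[\hat\Psi_i]$, Lemma \ref{lemma:cover} (2) shows that the image of this graph under the branch $\hat G_i$ is admissible.

The jets at $u=0$ of the submanifolds contained in $S'$ form a graph over $\hat Z$. It is admissible by Lemma
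\ref{lemma:cover} (3), because $\Gamma$ is $C^{n+1}$-close to a map independent of $Z$. Iterate this graph as above, and take
the intersection of the nested preimages. We obtain a germ $N_0\subset S'$ at $u=0$ and a sequence of branches such
that the jets of all the images $N_j=g^{jn_\nu}(N_0)$ satisfy
\begin{equation}
\label{eqn:bounded}
\hat Y\in\cK,\qquad\|\hat X\|,\ \|\hat Z\|\leq1/4 .
\end{equation}
The base points of the $N_j$ stay in $\mathbb B$ and follow these branches. So they lie on local stable manifolds
$W_j=\{(v,Z)=\beta_j(X,u)\}$ of $\Lambda_0(g)$, with $g^{n_\nu}(W_j)\subset W_{j+1}$.

\medskip
\noindent\emph{The order of contact.}
On $N_j$ consider the function
\[
\Delta_j(u)=(v(u),Z(u))-\beta_j(X(u),u).
\]
It vanishes at the base point. By \eqref{eqn:bounded}, its $n$-jet there is bounded uniformly in $j$. We claim that the
$n$-jet of $\Delta_0$ is zero. Otherwise, let $s\leq n$ be the degree of its first non-zero Taylor term. The terms
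$\Delta_j^{(s)}$ of degree $s$ then satisfy
\[
\Delta^{(s)}_{j+1}\circ a_j=B_j\circ\Delta^{(s)}_j .
\]
Here $a_j$ is the derivative of $u\mapsto\bar u$ along $N_j$, and $B_j$ is the map induced by $Dg^{n_\nu}$ between the
normal spaces of $W_j$ and $W_{j+1}$, in the coordinates $(v,Z)$.

The map \eqref{eqn:contraction} is $2/5$-Lipschitz, and the slopes of $N_j$ and $N_{j+1}$ are at most $1/4$. Hence
$\|a_j\|\leq2/5$. Next, let a vector with $(\delta X,\delta u)=0$ and $(\delta v,\delta Z)=\xi$ have image with
$(\delta\bar X,\delta\bar u)=\eta$ and $(\delta\bar v,\delta\bar Z)=\zeta$. Then
$\|\xi\|,\|\eta\|\leq\frac25\|\zeta\|$, and so
\[
\|B_j\xi\|=\|\zeta-D\beta_{j+1}\eta\|\geq\tfrac35\|\zeta\|\geq\tfrac32\|\xi\|.
\]
It follows that $\|\Delta_j^{(s)}\|$ grows exponentially. This contradiction proves the claim.

The base point of $N_0$ lies in $S\cap W_0$, since $R(0)=0$. Write $\Gamma=(\Gamma^X,\Gamma^v)$ and
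$\beta_0=(\beta^v,\beta^Z)$. In the coordinates $(u,Z)$ on $S$, the equations of $W_0$ are
\[
Z-\beta^Z(\Gamma^X(u,Z),u)=0,\qquad\Gamma^v(u,Z)-\beta^v(\Gamma^X(u,Z),u)=0 .
\]
The first is regular in $Z$, because $D\Gamma^X$ is small. Let $Z_*(u)$ be its solution. Substituting it in the left-hand
side of the second, we obtain a germ $\Delta(u)$.

The manifolds $S$ and $S'$ have the same $X$-component. Hence the $Z$-component of the claim shows that the function $Z(u)$
of $N_0$ has the same $n$-jet as $Z_*$. The $v$-component of the claim then gives
\[
\Delta(u)-R(u)=O(\|u\|^{n+1}).
\]
In particular $D\Delta(0)=0$. So $S$ and $W_0$ have a tangency of codimension $c$ with contact map $\Delta$.
This holds for every $g$ which is $C^{n+1}$-close to $f$, and Theorem B is proved. \qed

\end{document}
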